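\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Eb}{\mathbb E}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\cy}{cy}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\title{Contiguity and the Second-Order Detection Threshold for Correlated Erd\H{o}s--R\'enyi Graphs with Constant Average Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Two unlabeled graphs are either independent or subsampled with probability $s$ from a common parent $\mathcal G(n,\lambda/n)$. Feng located the strong detection threshold at $s=\min\{\lambda^{-1/2},\sqrt\alpha\}$, where $\alpha$ is Otter's constant. We show that for $s\le\sqrt\alpha$ the transition occurs at $\lambda s^2=1+\theta_*(s)/\log n$, and we identify the constant $\theta_*(s)>0$. Below this threshold the two models are mutually contiguous. We find the limit law of their likelihood ratio, hence the exact limit of the optimal testing error, and show that polynomial-time tests approach this error. In particular, for constant parameters strong detection is possible if and only if $\lambda s^2>1$ or $s^2>\alpha$.
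\end{abstract}

\section{Introduction}

We ask how well correlated sparse random graphs can be told from independent ones when the vertex correspondence is hidden. Draw a parent graph from $\mathcal G(n,\lambda_n/n)$ and subsample it twice independently, keeping each edge with probability $s_n$. Call the first subgraph $A$, and obtain $B$ by relabeling the second with a uniform permutation $\pi_*$. Let $\Pb$ be the law of $(A,B)$, let $\Qb$ be the product of its marginals, and let $L=\mathrm d\Pb/\mathrm d\Qb$. Throughout,
\[
\lambda_n\to\lambda\in(0,\infty),\quad s_n\to s\in(0,1),\quad d=\lambda s,\quad c=\lambda s^2,\quad \delta=\lambda_ns_n^2-1 .
\]
The least possible sum of the type-I and type-II errors is $1-\TV(\Pb,\Qb)$, and \emph{strong detection} means that it tends to zero. Let $\alpha\approx0.338$ be Otter's constant. Feng \cite{Feng} proved that strong detection is impossible when $c<1$ and $s^2<\alpha$. It is possible when $c>1$ \cite{DD} or $s^2>\alpha$ \cite{MWXY}. We determine what happens on the boundary, to second order in $c$, and the exact error below it.

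Our threshold involves two constants. Take a Poisson$(c)$ Galton--Watson tree, the \emph{common tree}, and augment it twice independently by giving each vertex Poisson$(d-c)$ further children, each carrying a Poisson$(d)$ Galton--Watson tree. Let $\nu$ be the law of the resulting pair of unlabeled rooted trees, and let $\mu$ be its marginal. Let $I=I(s)$ be the mutual information of the pair when $c=1$ and $d=1/s$. Next, let $\varrho(x)$ be the limit in probability of the largest edge-to-vertex ratio of a subgraph of $\mathcal G(n,x/n)$, which exists by \cite{AS}. For $s^2\le\alpha$ set
\[
\kappa=\log(s^{-2})-I(s),\qquad \beta=\lim_{x\downarrow0}\frac{\varrho(1+x)-1}{x},\qquad \theta_*(s)=\frac{\kappa}{\beta}.
\]
We will show that $\kappa>0$ and that $\beta$ exists and lies in $[1/3,\infty)$.

Below the threshold, the problem converges to testing between two laws $\Pb_\infty$ and $\Qb_\infty$ on the following independent blocks.
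\begin{itemize}
\item For each unlabeled tree $\mathbf T$ with $|\mathbf T|\ge1$ edges, there is a standard Gaussian pair. Its correlation is $s^{|\mathbf T|}$ under $\Pb_\infty$ and $0$ under $\Qb_\infty$.
\item For each $k\ge3$, there are two multisets of \emph{$k$-necklaces}, that is, unlabeled $k$-cycles with a rooted tree at each vertex. Under $\Qb_\infty$ they are independent, and each has Poisson$(d^k/2k)$ necklaces with i.i.d.\ $\mu$-trees. Under $\Pb_\infty$ each has Poisson$((d^k-c^k)/2k)$ such necklaces of its own. In addition there are Poisson$(c^k/2k)$ pairs of necklaces, one for each multiset, whose corresponding trees are i.i.d.\ $\nu$-pairs.
\end{itemize}

\begin{thm}\label{main}
\begin{enumerate}
\item[(1)] Suppose $s_n^2\le\alpha$ and $\limsup\delta\log n<\theta_*(s)$. Then $\Pb$ and $\Qb$ are mutually contiguous. The laws $\Pb_\infty$ and $\Qb_\infty$ are equivalent, under $\Qb$ the ratio $L$ converges in distribution to $\Lambda=\mathrm d\Pb_\infty/\mathrm d\Qb_\infty$, and
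\[
\TV(\Pb,\Qb)\to\TV(\Pb_\infty,\Qb_\infty)\in(0,1).
\]
For every $\epsilon>0$, some polynomial-time test has total error within $\epsilon$ of the optimum for all large $n$.
\item[(2)] Suppose $s^2>\alpha$, or $s^2\le\alpha$ and $\liminf\delta\log n>\theta_*(s)$. Then $\TV(\Pb,\Qb)\to1$.
\end{enumerate}
\end{thm}

\begin{remark}
For constant parameters the theorem leaves no case open: Result~(1) applies exactly when $\lambda s^2\le1$ and $s^2\le\alpha$. It is new in the interior of this region too. The bound $\TV\le1-\Omega(1)$ of \cite{Feng} does not exclude tests with vanishing type-I error and positive power, whereas contiguity does. Result~(2) is new when $c=1$ and $s^2\le\alpha$, and its other cases are those of \cite{DD,MWXY}.
\end{remark}

\subsection{Backgrounds and related works}

The model is due to Pedarsani and Grossglauser \cite{PG}. Wu, Xu and Yu \cite{WXY} studied detection through a conditional second moment organized by edge orbits. Ding and Du \cite{DD} related the threshold to densest subgraphs, and Mao, Wu, Xu and Yu \cite{MWXY} introduced signed tree counts. We use all three ideas. The likelihood ratio of a $\nu$-pair was computed in \cite{GML} and diagonalized in \cite{GMS}. Recent work treats sampled subgraphs \cite{HY} and several graphs \cite{AH}. We describe how our argument relates to the closest results.
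\begin{itemize}
\item {\bf Comparison to \cite{Feng}.} There one conditions on the intersection graph being a forest, and the second moment becomes a sum over unlabeled forests. We keep this summation. However, the conditioning event has vanishing probability when $c=1$, and in our range the intersection graph may have a 2-core with $\Theta(n/\log^2n)$ vertices.
\item {\bf The second-order term.} A common subgraph with $j$ edges and $j-k$ vertices contributes about $k\log n-\kappa j$ to $\log L$, and the best available ratio $k/j$ is $\beta\delta$. The term $I$ in $\kappa$ comes from the neighborhoods of its vertices, which the density test of \cite{DD} does not use.
\item {\bf The limit law.} We match a second moment with the part explained by local statistics, as in small subgraph conditioning \cite{RW,Jan95}. Here both trees and decorated cycles contribute.
\end{itemize}

\subsection{Future directions}

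\underline{Finer windows.} We do not treat $\delta\log n\to\theta_*(s)$, nor sequences with $s_n^2$ decreasing to $\alpha$ below the threshold in $\delta$.

\underline{Computation.} Our test for Result~(2) searches exhaustively. The low-degree bounds of \cite{DDL} suggest that this cannot be done efficiently when $s^2<\alpha$.

\subsection{Notations}

Put $p=\lambda_n/n$, $q=ps_n$, $r=ps_n^2$, $\rho=s_n(1-p)/(1-q)\le s_n$ and $m=\delta^2n$. Write $(n)_v=n!/(n-v)!$. A graph $S$ has $|S|$ edges, $v(S)$ vertices and $\cp(S)$ components. Its excess is $\ex(S)=|S|-v(S)$, and $\cy(S)=\ex(S)+\cp(S)$. The graph $A\setminus S$ is $A$ with the edges of $S$ deleted. A \emph{core} is a graph of minimum degree at least two. We write whp for ``with probability $1-o(1)$''.

Let $\Pb_*$ be the law of $(A,B,\pi_*)$. Let $H_\pi$ be the graph of pairs $e$ with $A_e=B_{\pi e}=1$, and let $H=H_{\pi_*}\sim\mathcal G(n,r)$. We have $L=\frac1{n!}\sum_\pi\ell_\pi$, where $\ell_\pi=\prod_e\ell(A_e,B_{\pi e})$ and
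\[
\ell(1,1)=\frac1p,\qquad \ell(1,0)=\ell(0,1)=\frac{1-s_n}{1-q},\qquad \ell(0,0)=1+\frac{r-q^2}{(1-q)^2}.
\]
The product restricted to a set $E$ of pairs is $\ell_\pi^E$.

\section{Proof of the main theorem}

\subsection{Trees and cores}

We use three known facts about unlabeled rooted trees $\mathbf t$. First \cite{Otter},
\begin{equation}\label{otter}
\sum_{\mathbf t}\alpha^{v(\mathbf t)}=1 .
\end{equation}
Let $g_D$ be the density of $\nu$ with respect to $\mu\otimes\mu$ on trees cut at depth $D$. Second \cite{GML}, $g_0=1$ and
\begin{equation}\label{rec}
g_D(t,t')=\e^{c}\sum_{\mathfrak m}(1-s)^{u(\mathfrak m)}\prod_{(i,j)\in\mathfrak m}\lambda^{-1}g_{D-1}(t_i,t'_j).
\end{equation}
Here $\mathfrak m$ runs over partial matchings between the children of the two roots, $u(\mathfrak m)$ counts the unmatched children, and $t_i,t'_j$ are the subtrees at the children. Third \cite{GMS}, there are functions $f_{D,\mathbf t}$, orthonormal in $L^2(\mu)$ and indexed by the trees of depth at most $D$, such that
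\begin{equation}\label{eig}
g_D(t,t')=\sum_{\mathbf t}s^{|\mathbf t|}f_{D,\mathbf t}(t)f_{D,\mathbf t}(t').
\end{equation}

These facts give $\kappa>0$. Indeed, take $c=1$ and $s^2\le\alpha$. Then $\Eb_\nu[s^2g_D]\le1$ by \eqref{otter} and \eqref{eig}. When both trees are single vertices, $s^2g_D=\e s^2<1$, and the probability of this does not depend on $D\ge1$. Since $\log x<x-1$ for $x\ne1$, we get $-\kappa=\lim_D\Eb_\nu\log(s^2g_D)<0$.

We also need to count cores. A connected core of excess $0$ is a cycle. One of excess $k\ge1$ is a subdivision of a connected multigraph, its kernel, with at most $2k$ vertices and $3k$ edges. Choosing a spanning tree and $k+1$ further edges shows that there are $O(k)^k$ kernels. With $j$ edges in total, there are at most $\binom{j+3k}{3k}$ choices of path lengths. So for an absolute constant $\mathsf C$,
\begin{equation}\label{count}
\#\{\text{unlabeled connected cores with $j$ edges and excess $k$}\}\le(\mathsf Cj^3/k^2)^k .
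\end{equation}
Each has at most $n^{-k}(1+\delta)^j$ copies in $H$ in expectation.

\begin{lemma}\label{dense}
The limit $\beta$ exists and lies in $[1/3,\infty)$. If $\delta\to0$ and $\delta\ge(\log n)^{-2}$, then the following hold.
\begin{enumerate}
\item[(a)] Whp the 2-core $C$ of $H$ has $m\le v(C)\le|C|\le3m$, $\cy(C)\le\delta m$ and $\cp(C)\le\sqrt n$.
\item[(b)] For every $x>0$ there is $\eta>0$ such that whp every connected core $K\subset H$ with $\ex(K)\ge x\delta|K|$ has $|K|\ge\eta m$.
\item[(c)] The maximum of $\ex(K)/(\delta|K|)$ over connected cores $K\subset H$ tends to $\beta$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Whp the components other than the giant are trees or unicyclic, and the unicyclic ones have $O_{\Pb}(\delta^{-2})$ vertices in total \cite{Luc,Jan03}. By \cite[Theorem~2]{DKLP}, a property holds whp for the 2-core of the giant if it holds whp in the following model. The kernel is a random multigraph with given degrees, all at least three. It has $N=(\frac43+o(1))\delta^3n$ vertices and $(2+o(1))\delta^3n$ edges. Its edges $f$ are replaced by paths with i.i.d.\ geometric lengths $l_f$ of mean $(1+o(1))/\delta$. This gives (a).

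For (b), let $k\ge x\delta j$. By \eqref{count}, the expected number of connected cores with parameters $(j,k)$ is at most $(\mathsf C_xj/m)^k$ for a constant $\mathsf C_x$. Take $\eta=1/(2\mathsf C_x)$. The sum over $k\ge1$ and $j\le\min\{\eta m,k/(x\delta)\}$ is $O(\sum_k2^{-k}k^2/(\delta^2m))=o(1)$.

For (c), fix $b>0$ and put $y_f=(1-b\delta l_f)_+$. With $S$ running over sets of kernel vertices,
\[
\Psi_b:=\max_{K\subset H}\big(\ex(K)-b\delta|K|\big)=\max_S\Big(\sum_{f\subset S}y_f-\#S\Big)=\max_{x\in[0,1]^N}\Big(\sum_{f=uv}y_f\min\{x_u,x_v\}-\sum_ux_u\Big).
\]
The empty graph is allowed, and the last equality follows by averaging over the level sets of $x$. At a cost $o(N)$, we may delete the edges at vertices of degree above three and replace the $\delta l_f$ by i.i.d.\ standard exponentials. The last objective is then concave and $O(\sqrt N)$-Lipschitz on a cube of diameter $\sqrt N$. Run $t$ steps of projected supergradient ascent from $0$, with step size $t^{-1/2}$ and ties split equally. By the standard guarantee for this method, the average iterate is within $O(N/\sqrt t)$ of the maximum. Each of its coordinates depends only on a weighted neighborhood of radius $t$, and the kernel converges locally to the 3-regular tree. The law of large numbers, followed by $t\to\infty$, gives $\Psi_b/(\delta m)\to\psi(b)$ in probability. The limit $\psi$ is nonincreasing and does not depend on the sequence $\delta$.

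Let $\beta_0=\sup\{b:\psi(b)>0\}$. The whole 2-core shows that $\psi(b)\ge\frac23-2b$, so $\beta_0\ge\frac13$. If $b<\beta_0$, then whp some connected core has $\ex(K)>b\delta|K|$. By (a) and (b), this forces $\beta_0<\infty$. If $b>b'>\beta_0$, such a core would give $\Psi_{b'}\ge(b-b')\eta\delta m$ by (b), contradicting $\psi(b')=0$. So (c) holds with $\beta_0$. Finally, let $\delta$ run sufficiently slowly through any given sequence $x_i\downarrow0$. Then (c) gives $(\varrho(1+x_i)-1)/x_i\to\beta_0$, so $\beta=\beta_0$.
\end{proof}

Fix integers $D$ and $R$. The \emph{neighborhood} of a vertex $u$ consists of the edges with an endpoint at distance less than $D$ from $u$. The \emph{type} of $u$ is the rooted isomorphism class of its neighborhood if that is a tree with at most $R$ vertices, and is $*$ otherwise. Let $g$ be the density of $\nu$ with respect to $\mu\otimes\mu$ on pairs of types, and let $w=\log g$. Then $w$ is bounded, $g$ has $\mu$-mean one in each variable, and $g=g_D$ when neither type is $*$. When $c=1$ we have $\Eb_\nu w\le I$, and $\Eb_\nu w$ is as close to $I$ as we wish if $D$ and then $R$ are large.

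A \emph{matched core} is a pair $z=(C,\phi)$, where $C$ is a core on a subset of $[n]$ and $\phi:V(C)\to[n]$ is injective. It is \emph{present} if $C\subset A$ and $\phi C\subset B$. Let $w_u(z)$ be the value of $w$ at the types of $u$ in $A\setminus C$ and of $\phi u$ in $B\setminus\phi C$.

\begin{lemma}\label{explore}
Let $v(S)=o(n)$ and condition $\Qb$ on $S\subset A$. The vertices of $S$ can be coupled with i.i.d.\ $\mu$-trees so that the following holds outside an exceptional set, whose size is dominated by $2\,\mathrm{Bin}(v(S),o(1))$. The type of $u$ in $A\setminus S$ is that of its tree, and if this type is not $*$, the neighborhood contains no other vertex of $S$.

The same holds under $\Pb_*$ given $\pi_*$ and $S\subset H$, for the two neighborhoods in $A\setminus S$ and $B\setminus\pi_*S$ and i.i.d.\ $\nu$-pairs. In this case, if neither type is $*$, the component of $u$ in $H\setminus S$ also agrees with the common tree to depth $D$.
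\end{lemma}

\begin{proof}
Explore from the vertices of $S$ in turn by breadth-first search, stopping once the types are determined. Each search touches $O(1)$ vertices, so $o(n)$ vertices are touched in all. Suppose $u$ is untouched when its turn comes. Whatever the past, with probability $1-o(1)$ its search finds only new vertices outside $S$ and agrees with the branching process. Otherwise we stop at the first discrepancy. We declare $u$ exceptional, together with the vertex of $S$ that was hit, if any.
\end{proof}

If $v(S)=O(m)$, there are more than $\epsilon m$ exceptional vertices with probability only $\e^{-\omega(m)}$. So Chernoff bounds for bounded functions of the types apply as in the i.i.d.\ case.

\subsection{Strong detection}

\begin{proof}[Proof of Result~(2)]
The cases $s^2>\alpha$ and $c>1$ are \cite[Theorem~1]{MWXY} and \cite[Theorem~1.1]{DD}. So assume $c=1$ and $s^2\le\alpha$. Choose $b<\beta$ and $\epsilon>0$ with $b\delta\log n\ge\kappa+4\epsilon$ for large $n$. Choose $D,R$ with $\Eb_\nu w\ge I-\epsilon$. Let $\mathcal D$ be the family of connected cores $K$ in $[n]$ with
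\[
\eta m\le|K|\le3m,\qquad b\delta|K|\le\ex(K)\le\delta m .
\]
For small $\eta$, Lemma~\ref{dense} shows that whp $H$ contains a member of $\mathcal D$. In this range \eqref{count} is at most $O(n)^k$, so $\sum_{K\in\mathcal D}r^{|K|}\le\e^{o(m)}$.

We reject $\Qb$ if some present $z=(K,\phi)$ with $K\in\mathcal D$ has $\sum_uw_u(z)\ge(I-2\epsilon)|K|$. Under $\Pb_*$, given $K\subset H$, the matched core with $\phi=\pi_*|_{V(K)}$ fails this inequality with probability $\e^{-\Omega(m)}$. By a union bound over $K$, we reject whp.

Under $\Qb$, given that $z$ is present, the inequality holds with probability at most $\e^{-(I-3\epsilon)|K|}$. This follows from Lemma~\ref{explore} and Markov's inequality, since $g$ has mean one. As $n^{v(K)}q^{2|K|}=r^{|K|}n^{-\ex(K)}\lambda_n^{|K|}$ and $\lambda=s^{-2}$, the rejection probability is at most
\[
\sum_{K\in\mathcal D}r^{|K|}\exp\big(-\ex(K)\log n+(\kappa+3\epsilon+o(1))|K|\big)\le\e^{-\epsilon\eta m+o(m)}.\qedhere
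\]
\end{proof}

\subsection{Reduction to a truncated second moment}

From now on we assume the hypotheses of Result~(1). Let $\mathcal U_M$ consist of the unlabeled trees with at least one edge and the unlabeled connected unicyclic graphs whose cycle has length at most $M$. Put
\[
Z_M=\prod_{\mathbf J\in\mathcal U_M}(1-s^{2|\mathbf J|})^{-1}.
\]

\begin{lemma}\label{limit}
We have $Z_M<\infty$ and $Z_M=\e^{o(M)}$. On the Gaussians and the necklaces of length at most $M$, the law $\Pb_\infty$ has a density $\Lambda_M>0$ with respect to $\Qb_\infty$, and $\Eb_{\Qb_\infty}\Lambda_M^2=Z_M$.
\end{lemma}

\begin{proof}
The sum of $\alpha^{|\mathbf J|}$ over trees is finite by \eqref{otter}. Draw $k$ i.i.d.\ rooted trees with probabilities $\alpha^{v(\mathbf t)}$. The sum of $\alpha^{|\mathbf J|}$ over unicyclic graphs with a $k$-cycle is the expected reciprocal size of the dihedral orbit of this sequence. It tends to $0$ as $k\to\infty$, because a short period becomes unlikely. This proves the first claim.

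The Gaussian block of $\mathbf T$ has a positive density with second moment $(1-s^{2|\mathbf T|})^{-1}$. Now consider $k$-necklaces cut at depth $D$. Each multiset is a Poisson process with the same intensity $\varpi$. Identify $L^2(\varpi)$ with the dihedrally invariant functions of $k$ trees, and let $\mathsf K$ be the operator on it with kernel $s^kg_D^{\otimes k}$. By \eqref{eig}, $\mathsf K$ has one nonzero eigenvalue $s^{|\mathbf J|}$ for each unicyclic $\mathbf J$ with a $k$-cycle and hanging trees of depth at most $D$. For bounded $f$, put $\mathsf E_f(\Xi)=\e^{-\int f\,\mathrm d\varpi}\prod_{x\in\Xi}(1+f(x))$. The exponential formula for Poisson processes gives
\[
\Eb_{\Pb_\infty}[\mathsf E_f(\Xi)\mathsf E_{f'}(\Xi')]=\exp\langle f,\mathsf Kf'\rangle .
\]
So conditional expectation from one multiset to the other acts as $\mathsf K^{\otimes j}$ on the $j$th Poisson chaos. Its squared Hilbert--Schmidt norm is $\prod_{\mathbf J}(1-s^{2|\mathbf J|})^{-1}$, and this is the second moment of the density of the block.

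The $L^2$ martingale convergence theorem lets us remove the cut and include all the Gaussians. A necklace block has a positive density, because with positive probability it contains no pair, and its law is then equivalent to the null law. Kakutani's theorem gives $\Lambda_M>0$.
\end{proof}

The signed count of a tree $\mathbf T$ in $A$ is $\sum_{S\cong\mathbf T}\prod_{e\in S}(A_e-q)$, normalized to have variance one. The pattern of a cycle $K\subset A$ is the sequence of types of its vertices in $A\setminus K$, up to dihedral symmetry. Consider finitely many signed tree counts in $A$ and $B$, and the numbers of cycles of length at most $M$ with each pattern, for some $D,R$. A bounded continuous function $h\ge0$ of these is called \emph{$M$-local}. We also view $h$ as a function of the Gaussians and necklaces.

\begin{lemma}\label{local}
If $h$ is $M$-local, then $\Eb_\Pb h\to\Eb_{\Pb_\infty}h$ and $\Eb_\Qb h\to\Eb_{\Qb_\infty}h$. The first limit is unchanged if we condition on $K\subset H$ for a cycle $K$ of fixed length greater than $M$. We may further condition on an event that depends only on the edges of $H$ meeting $V(K)$ and has conditional probability bounded away from zero.
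\end{lemma}

\begin{proof}
We treat $\Pb$, the case of $\Qb$ being simpler. All statistics are invariant under relabeling, so take $\pi_*=\mathrm{id}$. The signed counts of $\mathbf T$ in $A$ and $B$ have covariance $\rho^{|\mathbf T|}$, and different trees are uncorrelated. Each count has a normalizing factor of order $n^{-1/2}$. A joint cumulant of order $j$ is therefore $O(n^{-j/2})$ times a sum over $j$ copies of trees with connected union $S$, in which each term is $O(q^{|S|})$. As $v(S)\le|S|+1$, the cumulant is $O(n^{1-j/2})$. This gives the Gaussian limit.

The terms of a signed count that meet a fixed finite vertex set contribute $O_{\Pb}(n^{-1/2})$, even if finitely many edges are planted there. So conditioning on finitely many cycles and their patterns does not affect the Gaussian limit.

Now count separately the cycles in $A$ only, in $B$ only, and in both. Distinct short cycles at bounded distance span a subgraph of positive excess, so they contribute $o(1)$ to each factorial moment. For disjoint cycles, the types are asymptotically independent with laws given by $\mu$ or $\nu$, as in Lemma~\ref{explore}. Hence the mixed factorial moments, weighted by any bounded continuous function of the signed counts, converge to those under $\Pb_\infty$.

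For the last claims, plant $K$ and resample the other pairs meeting $V(K)$. This changes the signed counts by $o_{\Pb}(1)$, and whp it changes no cycle of length at most $M$ and no pattern. Both facts survive conditioning on an event of probability bounded away from zero.
\end{proof}

\begin{proposition}\label{second}
There are events $\mathcal G_M$ for $(A,B,\pi_*)$ and numbers $\epsilon_M=\e^{-\Omega(M)}$ with the following properties. For $\widetilde L_M=\Pb_*(A,B,\mathcal G_M)/\Qb(A,B)$ and every $M$-local $h$,
\[
\limsup_n\Eb_\Qb\widetilde L_M^2\le(1+\epsilon_M)Z_M,\qquad \liminf_n\Eb_{\Pb_*}[h\mathbf 1_{\mathcal G_M}]\ge(1-\epsilon_M)\Eb_{\Pb_\infty}h .
\]
\end{proposition}

\begin{proof}[Proof of Result~(1) assuming Proposition~\ref{second}]
Expanding the square and using Lemma~\ref{local},
\[
\limsup_n\Eb_\Qb(\widetilde L_M-h)^2\le(1+\epsilon_M)Z_M-2(1-\epsilon_M)\Eb_{\Qb_\infty}[\Lambda_Mh]+\Eb_{\Qb_\infty}h^2 .
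\]
As $h$ approaches $\Lambda_M$ in $L^2$, the right side tends to $3\epsilon_MZ_M$. This vanishes as $M\to\infty$ by Lemma~\ref{limit}. Also $\Eb_\Qb|L-\widetilde L_M|=\Pb_*(\mathcal G_M^c)\le\epsilon_M+o(1)$. So there are $M$-local functions $h_M$ such that, as $M\to\infty$,
\[
\Eb_{\Qb_\infty}|h_M-\Lambda_M|\to0,\qquad\limsup_n\Eb_\Qb|L-h_M|\to0 .
\]
By Lemma~\ref{local}, the $h_M$ are Cauchy in $L^1(\Qb_\infty)$. Hence $\Lambda_M$ converges in $L^1$ to $\Lambda=\mathrm d\Pb_\infty/\mathrm d\Qb_\infty$, and $L$ converges in distribution to $\Lambda$. Kakutani's theorem gives $\Lambda>0$, and Le Cam's first lemma gives mutual contiguity. Moreover $\TV(\Pb,\Qb)=\Eb_\Qb(1-L)_+\to\Eb_{\Qb_\infty}(1-\Lambda)_+$, which lies in $(0,1)$.

We may take $h_M$ piecewise linear with rational coefficients. The test $\mathbf 1\{h_M>1\}$ then runs in polynomial time, and its error exceeds the optimum by at most $\Eb_\Qb|L-h_M|$.
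\end{proof}

\subsection{The truncated second moment}

We use the following form of the orbit computation in \cite{WXY,DD,Feng}.

\begin{lemma}\label{orbit}
Let $\Gamma$ be a group of permutations of $[n]$ that preserves a set $E$ of pairs and a family $\mathcal J$ of subsets of $E$. Fix $\pi$, and let $\mathcal E_\sigma$ be the event that every $\sigma$-invariant $J\subset H_\pi\cap E$ belongs to $\mathcal J$. Then
\[
\frac1{\#\Gamma}\sum_{\sigma\in\Gamma}\Eb_\Qb\big[\ell^E_\pi\ell^E_{\pi\sigma}\mathbf 1_{\mathcal E_\sigma}\big]\le\sum_{[J]\in\mathcal J/\Gamma}\rho^{2|J|}.
\]
\end{lemma}

\begin{proof}
The measure $\ell^E_\pi\ell^E_{\pi\sigma}\Qb$ factorizes over the orbits $O$ of $\sigma$ on $E$. On one orbit it is a cyclic product of $2|O|$ entries of the matrix $\ell(x,y)\Qb(A_e=y)$, whose eigenvalues are $1$ and $\rho$. So this factor has mass $1+\rho^{2|O|}$. Its all-ones configuration has mass $s_n^{2|O|}\ge\rho^{2|O|}$. The factor is therefore a probability measure plus $\rho^{2|O|}$ times the point mass at all ones.

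Expanding the product gives $\sum_{J=\sigma J}\rho^{2|J|}P_J$, where $P_J$ is a probability measure under which $J\subset H_\pi$. Only $J\in\mathcal J$ can contribute on $\mathcal E_\sigma$. Averaging over $\sigma$ and applying Burnside's lemma finishes the proof.
\end{proof}

Let $z_\pi$ be the matched core formed by the 2-core of $H_\pi$ and the restriction of $\pi$. For $z=(C,\phi)$ and $z'=(C',\phi')$ define three subgraphs of $C'$:
\[
S_1=C'\cap C,\qquad S_2=\phi'^{-1}(\phi'C'\cap\phi C),\qquad F=F(z,z')=S_1\cap S_2 .
\]
Intersections are taken for both vertices and edges, so isolated vertices may occur. The next proposition is proved in Section~\ref{sec:large}.

\begin{proposition}\label{large}
Suppose $\delta\log n\to\theta\in(0,\theta_*)$, and fix $\eta>0$. There is an event $\mathcal B'$ with $\Pb_*(\mathcal B')\to1$ such that
\[
\frac1{(n!)^2}\sum_{\pi,\pi'}\Eb_\Qb\Big[\ell_\pi\ell_{\pi'};\ (A,B,\pi),(A,B,\pi')\in\mathcal B',\ |F(z_\pi,z_{\pi'})|\ge\eta m\Big]\to0 .
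\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{second}]
Let $a_0=2\cdot10^{-4}$ and $x_0=a_0/16$. Call a connected core $K$ \emph{thin} if $\ex(K)\le x_0|K|/\log n$. For large $n$, a thin core has $v(K)\ge|K|/2$, and a thin core of bounded size is a cycle. By \eqref{count}, there are at most $(j+1)\e^{a_0j/4}$ unlabeled thin cores with $j\le2n$ edges. Put
\[
\epsilon'_M=\sum_{j>M}(j+1)\e^{-a_0j/8},\qquad \epsilon_M=\e^{2\epsilon'_M}-1 .
\]
By passing to subsequences, we may assume that one of two cases holds.
\begin{itemize}
\item If $\limsup\delta\log n\le0$, let $\mathcal B$ be the event that all connected cores in $H$ are thin. It holds whp by Lemma~\ref{dense}(c) and monotonicity.
\item If $\delta\log n\to\theta\in(0,\theta_*)$, Lemma~\ref{dense}(b) gives $\eta>0$ such that whp all connected cores in $H$ with fewer than $\eta m$ edges are thin. Let $\mathcal B$ be the intersection of this event with $\mathcal B'$.
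\end{itemize}
Call a thin core $K\subset H$ \emph{bad} if fewer than $0.35\,v(K)$ of its vertices have no $H$-neighbor outside $V(K)$. Let $\mathcal G_M$ be the event that $\mathcal B$ holds and no bad core has more than $M$ edges.

Given $K\subset H$, each vertex of $K$ independently has no outside neighbor with probability at least $(1-r)^n\ge0.36$. By Hoeffding's inequality, $K$ is bad with conditional probability at most $\e^{-a_0v(K)}$. So for large $n$, the expected number of bad cores with more than $M$ edges is at most $\epsilon'_M$. Fix $M'>M$, and apply Lemma~\ref{local} to the bad cycles with length in $(M,M']$. This gives
\[
\limsup_n\Eb_{\Pb_*}[h\mathbf 1_{\mathcal G_M^c}]\le\epsilon'_M\Eb_{\Pb_\infty}h+\epsilon'_{M'}\sup h .
\]
Letting $M'\to\infty$ proves the second assertion.

For the first, expand $\widetilde L_M^2$ as a sum over $\pi$ and $\pi'=\pi\sigma$. In the second case, Proposition~\ref{large} lets us assume $|F(z_\pi,z_{\pi'})|<\eta m$. If $J\subset H_\pi$ is $\sigma$-invariant, then $J\subset H_{\pi'}$, and the 2-core of $J$ lies in $F(z_\pi,z_{\pi'})$. So in both cases, each component of $J$ either belongs to $\mathcal U_M$ or is \emph{long} in the following sense. Its 2-core $K$ is thin, $|K|>M$, and at least $0.35\,v(K)$ of the trees $\mathbf t_u$ hanging from $K$ are single vertices.

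A long component has at least $\sum_uv(\mathbf t_u)$ edges. By \eqref{otter}, the sum of $\alpha^{|\mathbf J|}$ over unlabeled long graphs $\mathbf J$ with 2-core $K$ is therefore at most
\[
\Pr\big(\mathrm{Bin}(v(K),\alpha)\ge0.35\,v(K)\big)\le\e^{-a_0v(K)},
\]
since $\alpha<0.34$. The sum over all long graphs is at most $\epsilon'_M$. Lemma~\ref{orbit}, with $\Gamma$ the full symmetric group, now gives
\[
\Eb_\Qb\widetilde L_M^2\le\e^{2\epsilon'_M}\prod_{\mathbf J\in\mathcal U_M}(1-\rho^{2|\mathbf J|})^{-1}+o(1).
\]
As $\rho^2\le\alpha$, the product tends to $Z_M$ by dominated convergence.
\end{proof}

\subsection{Pairs with large overlap}\label{sec:large}

It remains to prove Proposition~\ref{large}. Here $c=1$, $d=1/s$ and $m=\Theta(n/\log^2n)$. Fix $\gamma>0$ with $\beta\theta<\kappa-\gamma$, and put $\epsilon=\gamma\eta/10$. Let $\mathcal C$ be the family of cores $C$ in $[n]$ that satisfy the bounds of Lemma~\ref{dense}(a), have maximum degree at most $\log n$, and satisfy
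\begin{equation}\label{sparse}
\cy(F)\log n\le(\kappa-\gamma)|F|+m(\log n)^{-1/3}\qquad\text{for all }F\subset C .
\end{equation}
Whp the 2-core of $H$ lies in $\mathcal C$. To check \eqref{sparse}, note that $H$ has $n^{o(1)}$ cycles of length at most $(\log n)^{3/2}$ in expectation. So whp every such $F$ has at most $\sqrt n+3m(\log n)^{-3/2}$ components containing a cycle, and Lemma~\ref{dense}(c) bounds the excess of each. Below, all matched cores have $C\in\mathcal C$.

We record three counting facts. First, a spanning forest of $C\in\mathcal C$ has at most $2\delta m$ leaves. Its out-degrees, listed in depth-first order, differ from the all-ones sequence by $O(\delta m)$ in total. So such forests have $\e^{o(m)}$ isomorphism classes. The sum of $r^{|E_0|}$ over sets $E_0$ of additional edges is at most $(1+r)^{9m^2}=\e^{o(m)}$. Hence
\begin{equation}\label{total}
\sum_{C\in\mathcal C}r^{|C|}\le\e^{o(m)} .
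\end{equation}

Second, let $G$ be a member of $\mathcal C$ or a spanning forest of one. For a subgraph $S\subset G$, let $\partial_GS$ be the number of incidences between vertices of $S$ and edges of $G$ not in $S$. These incidences and one bit per component of $G$ determine $S$. Together with $\sum_u(\deg_Cu-2)\le2\delta m$, this gives, for $y>0$,
\begin{equation}\label{boundary}
\sum_{S\subset G}y^{\partial_GS}\le\e^{o(m)}(1+y)^{6m},\qquad \cp(S)-\delta m\le\partial_GS\le2\cp(S)+2\delta m .
\end{equation}

Third, a forest with $a$ components has at most
\begin{equation}\label{embed}
(6m)^a\e^{o(m)}
\end{equation}
embeddings into $C\in\mathcal C$. Indeed, an embedding is determined by the images of the roots and an ordering of the neighbors at these images and at all vertices of degree at least three. The latter vertices have total degree at most $6\delta m$, so they contribute at most $(\log n)^{6\delta m}=\e^{o(m)}$.

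Given $D,R$ and a constant $W$, call $z=(C,\phi)$ \emph{typical} if it is present and
\begin{equation}\label{typical}
\sum_{u\in V(S)}w_u(z)\ge Iv(S)-\epsilon m-W\partial_CS\qquad\text{for all }S\subset C .
\end{equation}

\begin{lemma}\label{one}
There are $D,R,W$ and an event $\mathcal B'$ with $\Pb_*(\mathcal B')\to1$, on which the 2-core of $H$ lies in $\mathcal C$, such that for all $z=(C,\phi)$,
\[
\frac{\Pb_*(A,B,\mathcal B',z_{\pi_*}=z)}{\Qb(A,B)}\le\frac{p^{-|C|}}{(n)_{v(C)}}\,\e^{Iv(C)+3\epsilon m}\,\mathbf 1\{z\text{ is typical}\}.
\]
\end{lemma}

\begin{proof}
\emph{Local conditions.} Let $z=z_{\pi_*}$, and let $T_u$ be the component of $u\in V(C)$ in $H\setminus C$. Call $u$ \emph{regular} if $T_u$ is a tree of height less than $D/2$, neither of its two types is $*$, and neither neighborhood contains another vertex of $C$ or $\phi C$, respectively. Let $U$ be the set of irregular vertices.

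Choose $\epsilon_1>0$ so small that $3\sqrt{2\epsilon_1}\le\epsilon/2$ and $\alpha^{-\epsilon_1m}\sum_{i\le\epsilon_1m}\binom{\lfloor3m\rfloor}{i}\le\e^{\epsilon m/2}$. The common tree is almost surely finite. So we can choose $D,R$ such that $\Eb_\nu w\ge I-\epsilon/6$ and a $\nu$-pair is irregular with probability at most $\epsilon_1/6$. Since $\nu(w<-x)\le\e^{-x}$, we have $\Eb_\nu w_-^2\le2$, and thus $\Eb_\nu[w;\text{regular}]\le I+\sqrt{2\epsilon_1}$.

Fix $C\in\mathcal C$, condition only on $C\subset H$, and take $\phi=\pi_*|_{V(C)}$. By Lemma~\ref{explore}, with probability $1-\e^{-\Omega(m)}$,
\begin{equation}\label{regular}
\#U\le\epsilon_1m,\qquad\sum_{u\in V(C)\setminus U}w_u(z)\le Iv(C)+\epsilon m .
\end{equation}
Likewise, for each $S$, inequality \eqref{typical} fails with probability at most $\e^{-\zeta m}$, where $\zeta>0$ does not depend on $W$. It cannot fail unless $\partial_CS=O(m/W)$. For large $W$ there are at most $\e^{\zeta m/2}$ such $S$, by \eqref{boundary}. A union bound using \eqref{total} shows that whp $z_{\pi_*}$ is typical and \eqref{regular} holds.

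\emph{The rest of the graph.} Let $V_0$ be the vertex set of the trees $T_u$ with $u$ regular. Let $\xi$ record $U$, these trees, and $\pi_*|_{V_0}$. Let $E$ be the set of pairs that avoid $V_0$ and are not contained in $U$. Call a subset of $E$ \emph{rooted} if it is a forest with at most one vertex of $U$ in each component. Then $H\cap E$ is rooted. Let $Y_{z,\xi}$ be the average of $\ell^E_\pi\mathbf 1\{H_\pi\cap E\text{ is rooted}\}$ over all $\pi$ that agree with $z$ and $\xi$. Apply Lemma~\ref{orbit} to the permutations fixing $V_0\cup U$ pointwise. By \eqref{otter}, each vertex of $U$ contributes at most $1/\alpha$, so
\[
\Eb_\Qb Y_{z,\xi}^2=O(\alpha^{-\#U}).
\]

Let $\mathcal E_{z,\xi}$ be the event that $\pi_*$ agrees with $z$ and $\xi$, that $C\subset H$, and that the trees listed in $\xi$ are components of $H\setminus C$. It involves no pair in $E$. Given $\mathcal E_{z,\xi}$, the law of the edges in $E$ and $\pi_*E$, restricted to the event that $H\cap E$ is rooted, has density $Y_{z,\xi}$ with respect to $\Qb$. So the probability that $(z,\xi)$ is realized and $Y_{z,\xi}>\e^{\epsilon m}$ is at most
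\[
\Pb_*(\mathcal E_{z,\xi})\,\e^{-\epsilon m}\,\Eb_\Qb Y_{z,\xi}^2 .
\]
For fixed $z$ and $U$, the events $\mathcal E_{z,\xi}$ are disjoint and have total probability at most $r^{|C|}/(n)_{v(C)}$. Sum over $z$ and over $U$ with $\#U\le\epsilon_1m$. By \eqref{total}, the result is at most $\e^{-\epsilon m/2+o(m)}$.

Let $\mathcal B'$ be the event that $C\in\mathcal C$, $z_{\pi_*}$ is typical, \eqref{regular} holds, and the realized $Y_{z,\xi}$ is at most $\e^{\epsilon m}$. We have shown that $\Pb_*(\mathcal B')\to1$.

\emph{The bound.} Fix $(A,B)$, $z$, and a value of $\xi$ that occurs on $\mathcal B'$. The edges of $C$ and of the regular trees have $\ell=1/p$. There are at most $n\,\#V_0+9m^2$ other pairs outside $E$. None of them is in $H_\pi$, so each has $\ell\le1+(1+o(1))/n$.

For regular $u$, let $b_u$ count the edges of $A\setminus C$ leaving $T_u$ and the edges of $B\setminus\phi C$ leaving its image. Each of these has $\ell=(1+o(1))(1-s)$. By regularity, no pair is counted twice. Since $\#V_0$ and $\sum_ub_u$ are $O(m)$, the permutations that realize $(z,\xi)$ contribute at most
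\[
\e^{o(m)}\frac{p^{-|C|}}{(n)_{v(C)}}\,Y_{z,\xi}\prod_{u\in V(C)\setminus U}\e^{v(T_u)}\lambda^{-|T_u|}(1-s)^{b_u}
\]
to $L$. Iterating \eqref{rec} shows that the factor at $u$, summed over all choices of $T_u$ and of its embedding into $B$, is at most $\e^{w_u(z)}$. Now use \eqref{regular} and $Y_{z,\xi}\le\e^{\epsilon m}$, and sum over the at most $\e^{\epsilon m/2}$ choices of $U$.
\end{proof}

\begin{lemma}\label{two}
There is a constant $W_1\ge1$ such that for all $z,z'$, with $a=\cp(S_1)+\cp(S_2)$,
\[
\Qb(z,z'\text{ typical}\mid z,z'\text{ present})\le W_1^a\exp\big(-I(v(C)+v(C')-|F|)+3\epsilon m+o(m)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{boundary}, both $\partial_{C'}F$ and $v(F)-|F|$ are at most $O(a+\delta m)$. Apply \eqref{typical} to $C$ and to the subgraph of $C'$ induced on $V(C')\setminus V(F)$. If $z$ and $z'$ are typical, we get
\[
\Sigma:=\sum_{u\in V(C)}w_u(z)+\sum_{u\in V(C')\setminus V(F)}w_u(z')\ge I(v(C)+v(C')-|F|)-2\epsilon m-O(a+\delta m).
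\]
Apply Lemma~\ref{explore} to $C\cup C'$ in $A$ and, independently, to $\phi C\cup\phi'C'$ in $B$. Let $\widetilde\Sigma$ be the same sum computed from the i.i.d.\ trees.

Call a vertex of $S_1$ a junction if it meets an edge lying in exactly one of $C,C'$, and define junctions in $B$ likewise. By \eqref{boundary} there are $O(a+\delta m)$ junctions. Take a vertex of $C$ that is neither a junction nor exceptional. Its types in $A\setminus C$ and in $A\setminus(C\cup C')$ agree, because restoring edges preserves the type $*$ and does not touch a neighborhood of any other type. The same holds for $C'$ and in $B$. So $|\Sigma-\widetilde\Sigma|\le\epsilon m+O(a+\delta m)$, except with probability $\e^{-\omega(m)}$.

Each term of $\widetilde\Sigma$ links a vertex of $A$ to a vertex of $B$, through $\phi$ or $\phi'$. These links contain no cycle. Indeed, a cycle would contain a link $(u,\phi'u)$ with $u\in V(C)$ and $\phi'u\in\phi V(C)$, and then $u\in V(F)$. Since $g$ has mean one in each variable, integrating out leaves one at a time gives $\Eb\,\e^{\widetilde\Sigma}=1$. Markov's inequality finishes the proof.
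\end{proof}

\begin{proof}[Proof of Proposition~\ref{large}]
Both $z$ and $z'$ are present with $\Qb$-probability $q^{2|C|+2|C'|-|S_1|-|S_2|}$, and $q^2/p=r$. By Lemmas~\ref{one} and~\ref{two}, the sum in the proposition is at most
\begin{equation}\label{pairs}
\e^{9\epsilon m+o(m)}\sum_z\frac{r^{|C|}}{(n)_{v(C)}}\sum_{z':|F|\ge\eta m}\Omega_z(z'),\qquad \Omega_z(z')=\frac{r^{|C'|}}{(n)_{v(C')}}\,q^{-|S_1|-|S_2|}\e^{I|F|}W_1^a .
\end{equation}
Fix $z$. For each $z'$, choose a spanning forest $T$ of $C'$ that contains a spanning forest of $F$. Put $T_i=T\cap S_i$ and $a_i=\cp(T_i)$, so that $a\le a_1+a_2$. Let $E_0$ be the set of edges of $C'$ outside $T\cup S_1\cup S_2$.

Consider the other edges of $C'$ outside $T$. One that lies in exactly one $S_i$ contributes $r/q\le1$ to $\Omega_z(z')$. One that lies in $F$ contributes $r/q^2\le n$, and there are $\cy(F)$ of these. Also $|T_i|\ge|F|-\delta m$, $nq\to1/s$ and $r^{|T|}/(n)_{v(T)}=n^{-2v(T)}\e^{o(m)}$. Therefore
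\[
\Omega_z(z')\le\e^{o(m)}\,n^{\cy(F)}(s^2\e^I)^{|F|}\cdot n^{-2v(T)+|T_1|+|T_2|}\,r^{|E_0|}\,W_1^{a_1+a_2}.
\]
As $s^2\e^I=\e^{-\kappa}$, condition \eqref{sparse} bounds $n^{\cy(F)}(s^2\e^I)^{|F|}$ by $\e^{-\gamma\eta m+o(m)}$.

To specify $z'$, it suffices to choose the following.
\begin{itemize}
\item The isomorphism class of $T$, in $\e^{o(m)}$ ways, and its subgraphs $T_1,T_2$.
\item Two injections of $V(T)$ into $[n]$, one taking $T_1$ into $C$ and the other taking $T_2$ into $\phi C$. By \eqref{embed}, there are at most $\e^{o(m)}\prod_{i=1,2}n^{v(T)-|T_i|-a_i}(6m)^{a_i}$ choices.
\item The edges of $S_1\cup S_2$ outside $T$. They are given by at most $\delta m$ edges of $C$ and $\phi C$, so there are $\e^{o(m)}$ choices.
\item The set $E_0$. The weights $r^{|E_0|}$ sum to $\e^{o(m)}$.
\end{itemize}
It follows that
\[
\sum_{z':|F|\ge\eta m}\Omega_z(z')\le\e^{-\gamma\eta m+o(m)}\max_T\Big(\sum_{S\subset T}(6W_1m/n)^{\cp(S)}\Big)^2 .
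\]
For each fixed $y\in(0,1)$ we eventually have $6W_1m/n\le y^2$. By \eqref{boundary}, the inner sum is then at most $\e^{o(m)}(1+y)^{6m}$. Since $y$ is arbitrary, it is $\e^{o(m)}$.

Finally, $\sum_zr^{|C|}/(n)_{v(C)}\le\e^{o(m)}$ by \eqref{total}. So \eqref{pairs} is at most $\e^{(9\epsilon-\gamma\eta)m+o(m)}=\e^{-\epsilon m+o(m)}$, which tends to zero.
\end{proof}

\end{document}
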